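\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{step}{Step}
\numberwithin{equation}{section}
\newcommand{\MO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\kb}{{\overline k}}
\newcommand{\NE}{\overline{\operatorname{NE}}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}

\title{On geometric normality of regular Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that regular Fano threefolds over fields of characteristic $p\geq 7$ are geometrically normal. The bound is optimal: we construct a geometrically non-reduced one in characteristic five. As an application, Mori fibre spaces of relative dimension three with smooth total space have normal general fibres when $p\geq 7$.
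\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Inductive arguments in birational geometry often pass from a Mori fibre space $V\to B$ to its general fibre. In positive characteristic this fibre may be non-normal, or even non-reduced, although $V$ is smooth. Equivalently, the generic fibre is a regular Fano variety over an imperfect field which need not be geometrically normal. Given the dimension of the fibre, one would like to know for which primes this happens.

For curves the only such prime is two. For surfaces they are two and three \cite[Theorem 1.5]{PW22}. In both cases these are the primes $p\leq n+1$, for which an $n$-dimensional hypersurface of degree $p$ is Fano. We settle the problem for threefolds, where the prime five also occurs.

\begin{thm}[Theorem \ref{t-main}]\label{i-main}
Let $k$ be a field of characteristic $p\geq 7$. Let $X$ be a regular projective threefold over $k$ such that $H^0(X,\MO_X)=k$ and $-K_X$ is ample. Then $X$ is geometrically normal over $k$.
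\end{thm}

No assumption is made on the Picard number of $X$ or on $[k:k^p]$.

\begin{thm}[Theorem \ref{t-example}]\label{i-example}
Let $\F$ be an algebraically closed field of characteristic five. Then the following hold.
\begin{enumerate}
\item Over $\F(t)$, there is a regular Fano threefold of Picard number one which is geometrically reduced but not geometrically normal.
\item Over $\F(s,t)$, there is a regular Fano threefold of Picard number one which is not geometrically reduced.
\end{enumerate}
\end{thm}

\begin{cor}[Corollary \ref{c-fibration}]
Let $\pi\colon V\to B$ be a Mori fibre space over an algebraically closed field of characteristic $p\geq 7$, with $V$ smooth and $\dim V-\dim B=3$. Then general fibres of $\pi$ are normal. This fails for $p=5$, even when $V$ is a fourfold.
\end{cor}

\subsection{Sketch of the proof of Theorem \ref{i-main}}

Suppose that $X$ is not geometrically normal. A wedge product of differentials of constants then vanishes along a divisor $\DD\neq 0$ on $X$. On the normalised base change $X_1$ of $X$ to $k^{1/p}$, the canonical divisor is the pullback of $K_X-(1-\frac1p)\DD$. We apply adjunction to prime divisors on $X_1$. Since $X$ is regular, every nonzero coefficient of the different is at least $1-\frac1p$ (Proposition \ref{p-adj}). We play this gap against the integrality of the intersection numbers of $K_X$ and $\DD$.

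\subsubsection{The case when $\rho(X_\kb)=1$}
Adjunction to a component of $\DD$ gives a plane, a scroll or a cone. The different then has a nonzero coefficient which is at most $4/p$. This contradicts the gap when $p\geq 7$ (Proposition \ref{p-nef}).

\subsubsection{The case when $\rho(X_\kb)\geq 2$}
The same method shows that $\DD$ can only be positive on extremal rays spanned by lines in planes with normal bundle of degree $-2$ (Propositions \ref{p-fibre} and \ref{p-div}). We rule these out by studying a second extremal ray.

\subsection{Related results}

\subsubsection{Base change and surfaces}
Tate's genus change formula was extended to higher dimensions in \cite{Tan18b}, \cite{PW22} and \cite{JW21}. Lemma \ref{l-bc} is a version of these results in which the correction term is recorded on $X$ itself. The question of non-normal fibres of Mori fibre spaces goes back to \cite{Kol91}. Fanelli and Schr\"oer proved that general fibres are normal when the total space is a terminal threefold \cite{FS20}. Our treatment of surfaces uses an argument of Reid \cite{Rei94}, which was applied to base changes of del Pezzo surfaces in \cite[Lemma 3.1]{BT22}.

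\subsubsection{Higher dimensions}
Let $X$ be a regular Fano variety of dimension $n$ and Picard number one. If $p>n+1$ and $X$ is not geometrically normal, then its normalised base change to $\kb$ is singular \cite[Theorem 1.4]{PW22}. If $p>2n+1$, then any geometric non-reducedness of $X$ comes from the base of a rational fibration \cite[Theorem 1.5]{JW21}. Neither result gives geometric reducedness of threefolds in any characteristic. We do not treat dimensions $n\geq 4$, or the smoothness of $X$.

\section{Preliminaries}

\subsection{Notation}

\begin{enumerate}
\item A \emph{variety} is an integral separated scheme of finite type over a field. A regular projective $k$-variety $X$ is \emph{Fano} if $H^0(X,\MO_X)=k$ and $-K_X$ is ample.
\item We write $\Omega_X$ for the sheaf of absolute differentials $\Omega_{X/\F_p}$.
\item Let $V$ be a projective variety over a separably closed field $k$, with normalisation $V^N$, and set $k':=H^0(V^N,\MO_{V^N})$. We denote by $\widetilde V$ the normalisation of $(V^N\times_{k'}\kb)_{\rm red}$. The morphism $\widetilde V\to V^N$ is a universal homeomorphism.
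\item Pullbacks of $\Q$-Cartier divisors are often denoted by the same letter. A projective curve over $\kb$ mapping to a projective $k$-variety $X$ defines a class in $N_1(X)$, by taking degrees over $\kb$.
\end{enumerate}

\subsection{Known results}

We collect here the results from the literature on which the proofs rely.

\begin{thm}[{\cite[Theorems 1.1 and 1.5]{PW22}}]\label{t-PW}
The following hold in characteristic $p>0$.
\begin{enumerate}
\item If $V$ is a normal projective variety over a separably closed field, then there is an effective $\Z$-divisor $B$ on $\widetilde V$ such that $K_{\widetilde V}+B$ is linearly equivalent to the pullback of $K_V$.
\item If $p\geq 5$, then regular Fano surfaces are geometrically normal.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite[Proposition 2.4 and Corollary 3.4]{Eke87}}]\label{t-Eke}
Let $g\colon Y\to X$ be a finite purely inseparable morphism of height one between normal varieties over a perfect field. Set $\mathcal F:=T_{Y/X}$. Then $K_Y\sim g^*K_X+(p-1)\det\mathcal F$. If $Y$ is regular and $\mathcal F$ is a subbundle of $T_Y$, then $X$ is regular.
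\end{thm}

By spreading out, this also applies over finitely generated extensions of a perfect field and their separable closures, with $T_Y$ the dual of $\Omega_Y$.

\begin{thm}\label{t-diff}
Let $\xi$ be the closed point of an excellent normal two-dimensional local scheme $V$ with a dualising complex. Let $E\ni\xi$ be a prime divisor such that $K_V+E$ is $\Q$-Cartier. Then the different on $E^N$ is effective. If one of its coefficients over $\xi$ is less than one, then the following hold.
\begin{enumerate}
\item This coefficient equals $1-\frac1m$ for some $m\in\Z_{>0}$, and $m=1$ only if $V$ is regular.
\item The class group of $V$ is generated by $E$.
\end{enumerate}
\end{thm}

Indeed, in this case $(V,E)$ is plt, and the exceptional curves of the minimal resolution form a chain met by $E$ at one end. See \cite[3.35 and Theorem 3.36]{Kol13} and \cite[Theorem 5.1]{Tan18a}, and \cite[\S17]{Lip69} for the class group.

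\begin{thm}[{\cite[Theorems 1.4 and 2.9]{CTX15}}]\label{t-CTX}
Let $Y$ be a normal projective variety over an uncountable algebraically closed field of characteristic $p>0$. Let $B$ be an effective divisor with $K_Y+B$ Cartier, and let $A$ be ample. Assume that $L:=K_Y+B+A$ is nef and not big. Then there is a proper morphism $U\to V$ from a non-empty open subset of $Y$, with positive-dimensional fibres, such that $L$ is numerically trivial on very general fibres.
\end{thm}

\subsection{Two elementary lemmas}

\begin{lem}[cf. \cite{Rei94}, {\cite[Lemma 3.1]{BT22}}]\label{l-Reid}
Let $S$ be a normal projective surface over an algebraically closed field, with minimal resolution $T$. Let $H$ be an ample Cartier divisor on $S$. If $K_T+H$ is not nef, then either $T=S\simeq\PP^2$, or $T$ is a $\PP^1$-bundle over a curve whose fibre $\ell$ satisfies $H\cdot\ell=1$.
\end{lem}

\begin{proof}
There is a $K_T$-negative extremal ray on which $K_T+H$ is negative. Its curves $\ell$ are not exceptional over $S$, so $H\cdot\ell\geq1$ and $K_T\cdot\ell\leq-2$. We conclude by \cite[Theorem 1.28]{KM98}.
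\end{proof}

If $\Delta\geq 0$ and $K_S+\Delta$ is $\Q$-Cartier, we write its pullback to the minimal resolution as $K_T+\Delta_T$. Then $\Delta_T\geq0$.

\begin{lem}\label{l-parity}
Let $X$ be a regular projective threefold over a field and let $E$ be a divisor on $X$. Then $K_X\cdot E^2$ is even.
\end{lem}

\begin{proof}
The function $L\mapsto\chi(X,L)$ is a polynomial with cubic part $L^3/6$. Serre duality gives $\chi(L)=-\chi(K_X-L)$, so its quadratic part is $-K_X\cdot L^2/4$. Hence $\chi(E)+\chi(-E)-2\chi(\MO_X)=-K_X\cdot E^2/2$.
\end{proof}

\section{Adjunction after a Frobenius base change}

The goal of this section is to attach a log surface to each prime divisor on a regular Fano threefold (Proposition \ref{p-adj}). As a first application, we settle the case of Picard number one (Proposition \ref{p-nef}).

\subsection{The divisor $\DD$}

\begin{nota}\label{n-main}
We work in the following setting until the end of Section \ref{s-rays}.
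\begin{enumerate}
\item $\F$ is an uncountable algebraically closed field of characteristic $p\geq7$, and $k$ is the separable closure of a finitely generated extension of $\F$.
\item $X$ is a regular Fano threefold over $k$, and $H:=-K_X$.
\item $t_1,\dots,t_r\in k$ is a maximal family whose differentials are linearly independent in $\Omega_{K(X)}$. Set $\tau_i:=t_i^{1/p}$.
\item $\DD$ is the divisorial part of the zero scheme of the section $\Theta:=dt_1\wedge\dots\wedge dt_r$ of the vector bundle $\Omega^r_X$.
\item $g\colon X_1\to X$ is the normalisation of $X$ in the field $K(X)(\tau_1,\dots,\tau_r)$. This field contains $k^{1/p}$ by maximality.
\end{enumerate}
\end{nota}

\begin{lem}\label{l-bc}
The following hold.
\begin{enumerate}
\item There is a $\Z$-divisor $C$ on $X_1$ such that $g^*\DD=pC$ and $K_{X_1}+(p-1)C\sim g^*K_X$.
\item If $\DD=0$, then $X$ is geometrically normal.
\end{enumerate}
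\end{lem}

\begin{proof}
Let us show (1). At a point of codimension one, $\MO_{X_1}$ has a $p$-basis $u_1,\dots,u_r$ over $\MO_X$ by \cite{KN82}. That is, $\MO_{X_1}=\MO_X[u_1,\dots,u_r]/(u_i^p-a_i)$ with $a_i\in\MO_X$. As $\Omega_{X_1}$ is free of the same rank as $\Omega_X$ there, $da_1\wedge\dots\wedge da_r$ does not vanish at this point. Write $\tau_i=P_i(u)$ with $P_i$ a polynomial over $\MO_X$, and set $J:=\det(\partial P_i/\partial u_j)$. Taking $p$-th powers gives $dt_i=\sum_j(\partial P_i/\partial u_j)^p\,da_j$, so
\[
\Theta=J^p\,da_1\wedge\dots\wedge da_r.
\]
On the other hand, $J$ is a local equation for the divisor $C$ of the section $d\tau_1\wedge\dots\wedge d\tau_r$ of $\det\Omega_{X_1/X}$. Thus $g^*\DD=pC$, and Theorem \ref{t-Eke} gives the second formula.

Let us show (2). The scheme $X\times_kk(\tau_1,\dots,\tau_r)$ is Cohen--Macaulay, and it is regular wherever $\Theta\neq0$. If $\DD=0$, it is therefore normal and equal to $X_1$. Then $k^{1/p}\subset H^0(X_1,\MO_{X_1})=k(\tau_1,\dots,\tau_r)$. Hence $X\times_kk^{1/p}$ is normal, which means that $X$ is geometrically normal.
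\end{proof}

Let $E$ be a prime divisor on $X$. We write $g^*E=e_EE_1$, where $E_1$ is prime. Since $g$ has height one, $e_E\in\{1,p\}$. In particular, $pW$ is Cartier for every $\Z$-divisor $W$ on $X_1$. Set
\[
S_E:=\widetilde{E_1},\qquad M_E:=H+\Big(1-\frac1p\Big)\DD-\frac1{e_E}E.
\]
For a curve $P\subset S_E$, let $\xi_P\in X_1$ be the image of its generic point.

\begin{prop}\label{p-adj}
There is an effective $\Q$-divisor $\Delta_E$ on $S_E$ with the following properties.
\begin{enumerate}
\item $K_{S_E}+\Delta_E\sim_\Q-M_E$.
\item Every nonzero coefficient of $\Delta_E$ is at least $1-\frac1p$.
\item If a curve $P$ is not a component of $\Delta_E$, then $X_1$ is regular at $\xi_P$.
\item If $P$ has coefficient less than one and $W$ is a $\Z$-divisor on $X_1$, then $W+jE_1$ is Cartier at $\xi_P$ for some $j\in\Z$.
\end{enumerate}
Moreover, the intersection number $H\cdot E$ on $S_E$ is even.
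\end{prop}

\begin{proof}
Let $\Delta_E$ be the sum of the pullback of the different on $E_1^N$ and the divisor given by Theorem \ref{t-PW}(1) for $E_1^N$. Lemma \ref{l-bc} implies (1). Since $p(K_{X_1}+E_1)$ is Cartier, the coefficients of the different lie in $\frac1p\Z$. By Theorem \ref{t-diff}, those less than one are $0$ or $1-\frac1p$. This gives (2), and the same theorem gives (3) and (4).

The scheme $E_\kb$ is irreducible, its multiplicity is a power of $p$, and $S_E\to(E_\kb)_{\rm red}$ has $p$-power degree. So $H\cdot E$ on $S_E$ and $H\cdot E^2$ on $X$ agree up to a power of $p$. The last assertion follows from Lemma \ref{l-parity}.
\end{proof}

We use (3) as follows. Given a $\Z$-divisor $W$ on $X_1$, move it by a linear equivalence so that it does not contain $E_1$. Its pullback to $S_E$ then has an integral coefficient along every curve $P$ such that $W$ is Cartier at $\xi_P$. In particular, it is integral away from the support of $\Delta_E$.

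\subsection{Components of $\DD$ with nef normal bundle}

\begin{prop}\label{p-nef}
Let $D$ be a component of $\DD$. If $D|_D$ is nef, then $D|_D\equiv0$. In particular, $\DD=0$ if $\rho(X)=1$.
\end{prop}

\begin{proof}
Suppose that $D|_D$ is nef and not numerically trivial. Write $\DD=mD+\DD'$, where $\DD'$ does not contain $D$. On $S:=S_D$, set
\[
\Delta:=\Delta_D+\Big(1-\frac1p\Big)\DD'|_S,\qquad \kappa:=\Big(1-\frac1p\Big)m-\frac1{e_D}.
\]
Then $K_S+\Delta\equiv-H-\kappa D$. By Lemma \ref{l-bc}, $p$ divides $me_D$. Hence either $\kappa=1-\frac2p$ or $\kappa\geq2-\frac3p>\frac32$. As $p\geq7$,
\begin{equation}\label{e-gap}
\text{every nonzero coefficient of $\Delta$ is at least } 1-\tfrac1p>\tfrac4p.
\end{equation}
Let $T$ be the minimal resolution of $S$. The divisor $K_T+H\equiv-\Delta_T-\kappa D$ is not nef, so Lemma \ref{l-Reid} leaves three cases.

Assume first that $S\simeq\PP^2$. Let $h,d\geq1$ be the degrees of $H$ and $D$ on $S$. Then $h+\kappa d+\deg\Delta=3$, and $hd$ is even by Proposition \ref{p-adj}. This forces $\kappa=1-\frac2p$ and $(h,d)\in\{(2,1),(1,2)\}$. Thus $\deg\Delta\in\{\frac2p,\frac4p\}$, contradicting \eqref{e-gap}.

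In the other two cases, $T$ is a $\PP^1$-bundle whose fibre $\ell$ satisfies $H\cdot\ell=1$. Hence
\[
\kappa D\cdot\ell+\Delta_T\cdot\ell=1.
\]

Assume that $D\cdot\ell>0$. Then $\kappa D\cdot\ell=1-\frac2p$ and $\Delta_T\cdot\ell=\frac2p$. By \eqref{e-gap}, the horizontal components of $\Delta_T$ are exceptional over $S$. As $T$ has at most one negative curve, there is exactly one such component $\Gamma$. Its coefficient is less than one, so $(K_T+\Gamma)\cdot\Gamma<(K_T+\Delta_T)\cdot\Gamma=0$. Therefore $\Gamma$ is rational, $T$ is a Hirzebruch surface, and $\Gamma$ is a section with $\Gamma^2=-n\leq-2$. Write $\Delta_T\equiv\frac2p\Gamma+\delta\ell$, where $\delta$ is the sum of the coefficients of $\Delta$. From $(K_T+\Delta_T)\cdot\Gamma=0$ we get
\[
\delta=2-n\Big(1-\frac2p\Big)\leq\frac4p.
\]
So $\delta=0$ by \eqref{e-gap}. This gives $n(p-2)=2p$, which is impossible.

Assume that $D\cdot\ell=0$. Then $D$ is numerically a positive multiple of $\ell$. No curve is contracted by $T\to S$, since such a curve would be horizontal and $D$-trivial. We have $\Delta\cdot\ell=1$, so by \eqref{e-gap} the horizontal part of $\Delta$ is a section $\Gamma$ with coefficient one. If $\delta$ is the sum of the vertical coefficients, then
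\[
2-2g(\Gamma)=H\cdot\Gamma+\kappa D\cdot\Gamma+\delta,
\]
where $H\cdot\Gamma$ and $D\cdot\Gamma$ are positive integers. It follows that $g(\Gamma)=0$, that both integers are one, and that $\delta=\frac2p$. This again contradicts \eqref{e-gap}.
\end{proof}

\section{Extremal rays}\label{s-rays}

In this section, we determine the extremal rays on which $\DD$ can be positive, and then prove the main theorem (Theorem \ref{t-main}). No contraction theorem is needed.

\subsection{Types of extremal rays}

\begin{lem}\label{l-cone}
The cone $\NE(X)$ is spanned by finitely many rational curves on $X_\kb$. Every rational curve on $X_\kb$ moves in a positive-dimensional family.
\end{lem}

\begin{proof}
Spread $X$ out over $\F$ and extend scalars to $\kb$. This exhibits $X_\kb$ as a closed fibre of a flat projective morphism $\mathcal X\to B$ between smooth $\kb$-varieties, with $B$ affine. Every complete curve on $\mathcal X$ lies in a fibre. Hence deformations in $\mathcal X$ of a curve through a fixed point of $X_\kb$ stay in $X_\kb$. Mori's proof of the cone theorem \cite[Theorems 1.13 and 1.24]{KM98} therefore applies to $X_\kb$, with the deformation estimates made on $\mathcal X$. Since $X_\kb\to X$ is a universal homeomorphism and $-K_X$ is ample, the first assertion follows.

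At the normalisation of a rational curve $\ell$, the scheme $\operatorname{Hom}(\PP^1,\mathcal X)$ has dimension at least $H\cdot\ell+3+\dim B$. So $\operatorname{Hom}(\PP^1,X_\kb)$ has dimension at least $4>\dim\operatorname{Aut}(\PP^1)$ there.
\end{proof}

For each extremal ray $R$, fix a nef divisor $L_R$ on $X$ with $L_R^\perp\cap\NE(X)=R$. We call $R$ \emph{divisorial} if $E\cdot R<0$ for some prime divisor $E$. The moving rational curves in $R$ then cover $E_\kb$. Thus $E$ is unique, and we call it the divisor of $R$. A divisorial ray is \emph{of point type} if it contains all the curves on $E$, and \emph{of curve type} otherwise.

\begin{lem}\label{l-curve}
Let $R$ be a ray of curve type with divisor $E$. Then the following hold.
\begin{enumerate}
\item $\widetilde E$ is a $\PP^1$-bundle over a curve. Its fibre $\ell$ lies in $R$ and satisfies $H\cdot\ell=1$ and $E\cdot\ell=-1$.
\item $S_E$ is $\Q$-factorial. The reduced inverse image $F\subset S_E$ of a general fibre $\ell$ lies in the smooth locus of $S_E$, and
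\begin{equation}\label{e-F}
\Delta_E\cdot F+M_E\cdot F\leq2.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Let $T$ be the minimal resolution of $\widetilde E$. By adjunction on $X$ and Theorem \ref{t-PW}(1), we have $K_T+B\sim_\Q E-H$ for some $B\geq0$. Let $\ell\subset T$ be a general member of a covering family of curves in $R$. Both $\ell$ and $L_R$ are nef and numerically nonzero on $T$, and $L_R\cdot\ell=0$. By the Hodge index theorem, they are proportional and $\ell^2=0$. Then
\[
-2\leq K_T\cdot\ell\leq E\cdot\ell-H\cdot\ell\leq-2.
\]
So $\ell$ is a fibre of a $\PP^1$-fibration, $H\cdot\ell=1$ and $E\cdot\ell=-1$. A singular fibre would contain $(-1)$-curves of total multiplicity at least two, each of positive $H$-degree. Hence $T$ is a $\PP^1$-bundle. Curves exceptional over $\widetilde E$ are $L_R$-trivial, hence vertical, so there are none. Thus (1) holds.

The morphism $S_E\to\widetilde E$ is a finite universal homeomorphism. So $S_E$ is $\Q$-factorial, $F$ avoids its singular points, and $F^2=0$. Then $K_{S_E}\cdot F\geq-2$, which is \eqref{e-F}.
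\end{proof}

\subsection{Rays on which $\DD$ is positive}

\begin{prop}\label{p-fibre}
Assume that $\rho(X)\geq2$. If an extremal ray $R$ is not divisorial, then $\DD\cdot R=0$.
\end{prop}

\begin{proof}
Every effective divisor is non-negative on $R$, so $L_R$ is not big. Set $Y:=\widetilde X$. By Theorem \ref{t-PW}(1), we have $L_R\sim K_Y+B+(L_R+H)$ with $B\geq0$. Let $U\to V$ be as in Theorem \ref{t-CTX}. We may assume that $V$ is affine. The general fibres have dimension one or two, because $L_R\not\equiv0$.

Let $X^\circ\subset X$ be the open subset corresponding to $U$. Sufficiently high $p^e$-th powers of generators of $\MO(V)$ are regular functions on $X^\circ$. They define a proper morphism from $X^\circ$ to an affine space, which has the same geometric fibres as $U\to V$ up to homeomorphism. Let $X^\circ\to Z$ be its Stein factorisation and set $K:=K(Z)$. The generic fibre $X_K$ is a regular Fano curve or surface over $K$. A regular conic in odd characteristic is smooth. Together with Theorem \ref{t-PW}(2), this shows that $X_K$ is smooth over $K$ in codimension one.

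On the smooth locus of $X_K$, the sheaf $\Omega_K\otimes_K\MO_{X_K}$ is a subbundle of $\Omega_{X_K}$. The form $\Theta$ comes from a nonzero element of $\Omega^r_K$, so it has no zeros there. Hence $\DD$ is disjoint from the general fibres of $U\to V$. Curves in very general fibres lie in $R$, so $\DD\cdot R=0$.
\end{proof}

\begin{prop}\label{p-div}
Let $R$ be a divisorial ray with divisor $E$, and assume that $\DD\cdot R>0$. Then the following hold.
\begin{enumerate}
\item $R$ is of point type, $e_E=p$, and $S_E\simeq\PP^2$.
\item $\Delta_E=(1-\frac1p)\Sigma$ for some line $\Sigma$.
\item A line $\lambda\subset S_E$ satisfies $H\cdot\lambda=\DD\cdot\lambda=1$ and $E\cdot\lambda=-2$.
\end{enumerate}
\end{prop}

\begin{proof}
The Cartier divisors $H$, $\DD$ and $-E$ are positive on $R$. So any curve $F$ with nonzero class in $R$ satisfies $M_E\cdot F\geq2$, and equality implies $E_1\cdot F=-\frac1p$.

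Suppose that $R$ is of curve type. Then \eqref{e-F} gives $\Delta_E\cdot F=0$ and $E_1\cdot F=-\frac1p$. But $F$ avoids $\Delta_E$ and the singular points of $S_E$, so $E_1\cdot F\in\Z$ by Proposition \ref{p-adj}(3). This contradiction shows that $R$ is of point type.

Let $T$ be the minimal resolution of $S_E$, and let $K_T+\Delta_T$ be the pullback of $K_{S_E}+\Delta_E$. As $M_E-H$ is ample on $S_E$, Lemma \ref{l-Reid} applies. Suppose that $T$ is a $\PP^1$-bundle with fibre $\ell$. As before, $\Delta_T\cdot\ell=0$ and $E_1\cdot\ell=-\frac1p$, which is impossible if $T=S_E$. So $T\to S_E$ contracts the negative curve $\Gamma$ of $T$. It is horizontal, hence not a component of $\Delta_T$. From $(K_T+\Delta_T)\cdot\Gamma=0$ we deduce that $\Gamma$ is a $(-2)$-curve and $\Delta_T=0$. Then $E_1$ pulls back to a $\Z$-divisor on $S_E$, whose double is Cartier. This contradicts $E_1\cdot\ell=-\frac1p$.

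Hence $S_E\simeq\PP^2$. Let $h,c,d\geq1$ be the degrees of $H$, $\DD$, $-E$. We have
\[
h+\Big(1-\frac1p\Big)c+\frac d{e_E}+\deg\Delta_E=3.
\]
In particular $c<p$. The divisor $C$ of Lemma \ref{l-bc} has degree $c/p\notin\Z$ on $S_E$. So $\Delta_E\neq0$, and $\deg\Delta_E\geq1-\frac1p$. It follows that $h=c=1$, $e_E=p$ and $d\leq2$. Finally, $hd$ is even by Proposition \ref{p-adj}. Thus $d=2$ and $\deg\Delta_E=1-\frac1p$.
\end{proof}

\subsection{General case}

The rays in Proposition \ref{p-div} are numerically of the same kind as Mori's contraction of a plane with normal bundle $\MO(-2)$ \cite{Mor82}. To exclude them we use a ray which is positive on the plane, a device familiar from complex Fano manifolds (cf. \cite{CD15}).

\begin{thm}\label{t-main}
Every regular Fano threefold $X$ over a field $k$ of characteristic $p\geq7$ is geometrically normal.
\end{thm}

\begin{proof}
We may descend $X$ to a finitely generated field and then make a separable extension of the base field. Both operations preserve regularity and do not affect geometric normality. So we may use Notation \ref{n-main}.

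Suppose that $X$ is not geometrically normal. Then $\DD\neq0$ by Lemma \ref{l-bc}, and $\rho(X)\geq2$ by Proposition \ref{p-nef}. Call an extremal ray \emph{bad} if $\DD$ is positive on it. By Proposition \ref{p-fibre}, every bad ray is as in Proposition \ref{p-div}. The divisors of distinct bad rays are disjoint, because a curve in the intersection would lie in both rays.

\begin{step}\label{s1}
Let $R$ be a bad ray with divisor $E$. Then the following hold.
\begin{enumerate}
\item[(i)] There is exactly one extremal ray $R'$ with $E\cdot R'>0$, and it is of curve type.
\item[(ii)] Its divisor $D$ is the unique component of $\DD$, other than $E$, which meets $E$.
\item[(iii)] The inverse image of $E$ in $\widetilde D$ is an irreducible negative curve $\Gamma_0$. All curves on $D$ lie in $R+R'$.
\end{enumerate}
\end{step}

Since $\DD\cdot R>0$, some component $D\neq E$ of $\DD$ meets $E$. Let $D$ be any such component. Then $D\cdot R>0$ and $D$ contains a curve in $R$, so $D|_D\not\equiv0$. By Proposition \ref{p-nef}, $D$ is not nef. Hence $D$ is the divisor of a ray $R'\neq R$, necessarily of curve type. Each component of the effective divisor $E|_{\widetilde D}$ lies in $R$, so it has negative intersection with $E$ and thus negative self-intersection. As $\widetilde D$ is a $\PP^1$-bundle, we obtain (iii) and $E\cdot R'>0$.

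Both (i) and (ii) now follow if no extremal ray $R''\neq R'$ satisfies $E\cdot R''>0$. Suppose that there is one. The three extremal rays $R,R',R''$ are linearly independent. By Lemma \ref{l-cone}, there is a generically finite morphism $W\to X_\kb$ from a smooth projective surface with a $\PP^1$-fibration whose fibres lie in $R''$. The components of these fibres lie in $R''$ by extremality. The pullback of $E$ has a horizontal component, whose class lies in $R$. Hence all curves on $W$ have classes in the linear span of $R$ and $R''$.

The image of $W$ meets $E$ in a curve, so it meets $D$. It is not contained in $D$, by (iii). Thus $D|_W$ is an effective divisor with nonzero class. This class lies in the span of $R,R'$ and in the span of $R,R''$, hence in $R$. We get $(D|_W)^2>0$ and $L_R\cdot D|_W=0$. By the Hodge index theorem, the nef divisor $L_R$ is numerically trivial on $W$. This contradicts $L_R\cdot R''>0$ and completes Step \ref{s1}.

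\medskip

Let $\DD^+$ be the sum of $\DD$ and one half of the divisors of all bad rays. It is trivial on every bad ray. Being effective and nonzero, it is positive on some extremal ray $R'$. As $\DD\cdot R'\leq0$, we have $E\cdot R'>0$ for the divisor $E$ of some bad ray $R$. This bad ray is unique by Step \ref{s1}(iii).

Let $D$ and $\Gamma_0$ be as in Step \ref{s1}. Let $\lambda\subset S_E$ be a line. Let $\ell\subset\widetilde D$ and $F\subset S_D$ be as in Lemma \ref{l-curve}, so that $F\equiv h\ell$ with $h:=H\cdot F$. Let $\Gamma\subset S_D$ be the curve over $\Gamma_0$. Set
\[
n:=E\cdot\ell\geq1,\qquad b:=D\cdot\lambda\geq1.
\]
By the choice of $R'$, we have
\begin{equation}\label{e-choice}
-\frac n2<\DD\cdot\ell\leq0.
\end{equation}

\begin{step}\label{s2}
If $\DD\cdot\ell=0$, then $p$ divides $n$. In particular, $n\geq3$ in all cases.
\end{step}

The second assertion follows from the first and \eqref{e-choice}. Assume that $\DD\cdot\ell=0$. Then \eqref{e-F} reads $\Delta_D\cdot F+h(1+1/e_D)\leq2$. So $h=1$ and $\Delta_D\cdot F<1$. By Proposition \ref{p-adj}(2), $\Delta_D$ has at most one horizontal component. Note that $E_1\cdot F=n/p$.

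If $X_1$ is regular at $\xi_\Gamma$, then $E_1$ pulls back to an integral multiple of $\Gamma$ on $S_D$. Hence $n/p\in\Z$.

Otherwise, Proposition \ref{p-adj}(3) shows that $\Gamma$ is the horizontal component of $\Delta_D$. Applied to $E$, it also shows that $\xi_\Gamma=\xi_\Sigma$, where $\Delta_E=(1-\frac1p)\Sigma$. By Proposition \ref{p-adj}(4), the divisor $G:=C+jE_1$ is Cartier at this point for some $j\in\Z$. So $G$ is integral on $S_E$, and its horizontal part on $S_D$ is integral. Therefore
\[
G\cdot\lambda=\frac{1-2j}p\qquad\text{and}\qquad G\cdot F=\frac{jn}p
\]
are integers. The first shows that $p\nmid j$, and then the second shows that $p\mid n$.

\begin{step}\label{s3}
We have $b=1$, $e_D=p$ and $\DD\cdot\ell\geq-1$.
\end{step}

Write $\DD=xE+yD+\DD'$, where $\DD'$ contains neither $E$ nor $D$. Then $\DD'\cdot\ell\geq0$, and $\DD'\cdot\lambda=0$ by Step \ref{s1}(ii). The class $\lambda+b\ell$ is $D$-trivial. Intersecting it with $\DD$, we get
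\[
0\leq x(nb-2)\leq1+b\,\DD\cdot\ell.
\]
So $\DD\cdot\ell\geq-1$. If $\DD\cdot\ell=-1$, then $x=0$ because $n\geq3$. If $\DD\cdot\ell=0$, then $x=0$ because $n\geq p$. Hence $1=\DD\cdot\lambda=yb$, that is, $y=b=1$. Since $p$ divides $ye_D$, we have $e_D=p$.

\begin{step}\label{s4}
We have $n\leq2$.
\end{step}

Set $u:=H\cdot\Gamma$, so that $\Gamma\equiv u\lambda$. By Step \ref{s3},
\[
M_D\cdot\Gamma=u\Big(2-\frac2p\Big)\qquad\text{and}\qquad M_D\cdot F\geq\frac{2h}p>0.
\]
Write $E|_{S_D}=a\Gamma$. Then $\Gamma^2=-2u/a$ and $a\,\Gamma\cdot F=nh$. Let $\beta$ be the coefficient of $\Gamma$ in $\Delta_D$. By \eqref{e-F}, $\beta\,\Gamma\cdot F<2$. If $\beta>1$, then $\Gamma\cdot F=1$ and $a=nh\geq3$. So $(\beta-1)/a<\frac13$ in all cases. Adjunction to $\Gamma$ gives
\[
-2\leq(K_{S_D}+\Gamma)\cdot\Gamma\leq-M_D\cdot\Gamma+(1-\beta)\Gamma^2<-u\Big(2-\frac2p-\frac23\Big).
\]
The last bracket exceeds one for $p\geq7$, so $u=1$.

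Thus $H\cdot\Gamma_0=1$, and $\Gamma_0$ maps birationally onto the reduced curve underlying $(D\cap E)_\kb$. This curve is the image of a line on $S_E$, as $b=1$. Hence $\Gamma_0$ is rational, $\widetilde D$ is a Hirzebruch surface, and $\Gamma_0$ is its negative section. Then $E|_{\widetilde D}=n\Gamma_0$ and $n\Gamma_0^2=E\cdot\Gamma_0=-2$. So $n\leq2$.

\medskip

Steps \ref{s2} and \ref{s4} contradict each other, which proves the theorem.
\end{proof}

\section{Pathological examples}

In this section, we show that Theorem \ref{t-main} fails for each prime $p\leq5$. Let $\F$ be an algebraically closed field of characteristic $p$.

\subsection{Characteristic two and three}

The following example is well known. Over $\F(t_1,\dots,t_4)$, the hypersurface
\[
\{x_0^p+t_1x_1^p+\dots+t_4x_4^p=0\}\subset\PP^4
\]
is regular and geometrically non-reduced. It is Fano when $p\leq3$.

\subsection{Characteristic five}

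The proof of Proposition \ref{p-nef} uses the inequality $\frac4p<1-\frac1p$, which becomes an equality for $p=5$. We construct counterexamples in this characteristic as quotients by foliations, a method used for del Pezzo surfaces by Maddock \cite{Mad16}.

\begin{thm}\label{t-example}
Assume that $p=5$. Then there exist regular Fano threefolds $X$ with $\rho(X)=1$ of the following two kinds.
\begin{enumerate}
\item $X$ is defined over $\F(t)$, and it is geometrically reduced but not geometrically normal.
\item $X$ is defined over $\F(s,t)$, and it is not geometrically reduced.
\end{enumerate}
\end{thm}

\begin{proof}
Set $k':=\F(\tau)$ in case (1) and $k':=\F(\sigma,\tau)$ in case (2). Let $k:=k'^5$. Consider the graded ring
\[
A:=k'[x,y,z,v,w]/(z^2-xv-yw),\qquad\deg(x,y,z,v,w)=(1,1,3,5,5),
\]
and set $Y:=\Proj A$. The punctured cone $U:=\Spec A\setminus\{0\}$ is regular. Put
\[
\theta:=\begin{cases}y\partial_\tau+x^5(x\partial_w-y\partial_v)&\text{in case (1),}\\ y\partial_\tau+x\partial_\sigma&\text{in case (2).}\end{cases}
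\]
As $p=5$, the following formulas define derivations of $A$:
\begin{align*}
\eta_0&:=x\partial_x+y\partial_y+3z\partial_z,&\eta_1&:=x\theta+z\partial_y+3w\partial_z,\\
\eta_2&:=y\theta-z\partial_x-3v\partial_z,&\eta_3&:=-z\theta+w\partial_x-v\partial_y.
\end{align*}
Here $\eta_0$ is the Euler derivation, and
\begin{equation}\label{e-rel}
x\eta_2=y\eta_1-z\eta_0,\qquad x\eta_3=w\eta_0-z\eta_1.
\end{equation}
Let $A'\subset A$ be the common kernel of $\eta_0$ and $\eta_1$. It is a finitely generated graded $k$-algebra containing $A^5$, and it is concentrated in degrees divisible by five. Set $X:=\Proj A'$ and let $\pi\colon Y\to X$ be the induced finite morphism.

\setcounter{step}{0}
\begin{step}
The morphism $\pi$ has degree five, $H^0(X,\MO_X)=k$, and $\rho(X)=1$.
\end{step}

Set $y_0:=y/x$, $z_0:=z/x^3$ and $w_0:=w/x^5$. The fraction field of $A$ is $k'(x,y_0,z_0,w_0)$. In these coordinates $\eta_0=x\partial_x$ and $\eta_1=x^2\delta$, where
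\[
\delta=y_0\partial_\tau+z_0\partial_{y_0}+3w_0\partial_{z_0}+
\begin{cases}\partial_{w_0}&\text{in case (1),}\\ \partial_\sigma&\text{in case (2).}\end{cases}
\]
Evaluating on the generators shows that $\delta^5=0$. Hence $K(X)=K(Y)^\delta$ has index five in $K(Y)$, and the fraction field of $A'$ has index $25$ in that of $A$. The elements of $k'$ killed by $\delta$ are exactly those of $k$, so $H^0(X,\MO_X)=k$. The divisor $\{x=0\}\subset Y$ is irreducible with complement $\mathbb A^3_{k'}$. Thus $\rho(X)=\rho(Y)=1$.

\begin{step}
$X$ is regular.
\end{step}

By Step 1 and \eqref{e-rel}, the derivations of $\MO_U$ over $A'$ form a saturated subsheaf of $T_U$ of rank two containing all the $\eta_i$. We check that two of the $\eta_i$ are independent at each point of $U$.
\begin{itemize}
\item Where $x\neq0$, we take $\eta_0$ and $\eta_1$. Indeed, $\eta_0x=x$ and $\eta_1x=0$, while $\eta_1w=x^7$ in case (1) and $\eta_1\sigma=x^2$ in case (2).
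\item Where $y\neq0$, we take $\eta_0$ and $\eta_2$. Indeed, $\eta_0y=y$, $\eta_2y=0$ and $\eta_2\tau=y^2$.
\item Where $x=y=0$, we have $z=0$ and $(v,w)\neq(0,0)$. The values of $\eta_1,\eta_2,\eta_3$ are $3w\partial_z$, $-3v\partial_z$ and $w\partial_x-v\partial_y$, and they span a plane.
\end{itemize}
So this subsheaf is a subbundle, and $\Spec A'\setminus\{0\}$ is regular by Theorem \ref{t-Eke}.

It remains to find, near each point of $X$, a homogeneous unit of degree five in a localisation of $A'$. Then $\Spec A'\setminus\{0\}$ is locally a product of $X$ with $\mathbb G_m$, and so $X$ is regular. In case (2), the elements $x^5,y^5,v,w\in A'$ have no common zero on $U$. In case (1), direct differentiation shows that $A'$ contains $x^5$, $y^5$, $v+\tau x^5$ and the element
\[
J:=\tau(w^2+x^7z)-2(xyzw+x^8y^2+xz^3)
\]
of degree ten. At a common zero of the first three on $U$, we have $J=\tau w^2\neq0$. There we use $w^5/J^2$.

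\begin{step}
We have $\pi^*\omega_X\simeq\MO_Y(-5)$. In particular, $-K_X$ is ample.
\end{step}

The charts $\{x\neq0\}$ and $\{y\neq0\}$ cover $Y$ outside a curve. On them, $T_{Y/X}$ is generated by the nowhere vanishing derivations $\eta_1/x^2$ and $\eta_2/y^2$ respectively. By \eqref{e-rel}, we have $\eta_2/y^2=(x/y)\,\eta_1/x^2$ on $K(Y)$. Hence $T_{Y/X}\simeq\MO_Y(-1)$. Adjunction gives $\omega_Y\simeq\MO_Y(-9)$. Theorem \ref{t-Eke} now shows that $\pi^*\omega_X\simeq\MO_Y(-9+4)$.

\medskip

We can now conclude. In case (1), we have $\tau\notin K(X)$. So $X\times_kk^{1/5}$ is integral with normalisation $Y$, and $X$ is geometrically reduced. This base change is not normal, because $\omega_Y\not\simeq\pi^*\omega_X$. In case (2), we have $[k':k]=25$, whereas the compositum $K(X)k'\subset K(Y)$ has degree at most five over $K(X)$. So the local artinian ring $K(X)\otimes_kk'$ is not a field, and $X$ is not geometrically reduced.
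\end{proof}

\section{Applications to Fano fibrations}

Finally, we translate Theorems \ref{t-main} and \ref{t-example} into statements about general fibres.

\begin{cor}\label{c-fibration}
Let $\F$ be an algebraically closed field of characteristic $p>0$. Then the following hold.
\begin{enumerate}
\item Let $\pi\colon V\to B$ be a projective morphism of $\F$-varieties with $\pi_*\MO_V=\MO_B$ and $\dim V-\dim B=3$. Assume that $V$ is smooth and $-K_V$ is $\pi$-ample. If $p\geq7$, then general fibres of $\pi$ are integral and normal.
\item If $p=5$, then there is a Mori fibre space from a smooth quasi-projective fourfold to a smooth curve whose closed fibres are all non-normal.
\end{enumerate}
\end{cor}

\begin{proof}
In (1), the generic fibre is a regular Fano threefold over $K(B)$. By Theorem \ref{t-main} it is geometrically normal, hence geometrically integral. Both properties extend to the fibres over a non-empty open subset of $B$.

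For (2), spread out the threefold of Theorem \ref{t-example}(1) to a projective morphism $V\to B$, where $B\subset\mathbb A^1_\F$ is open. After shrinking $B$, the fourfold $V$ is smooth, $-K_V$ is ample over $B$, and all closed fibres are integral and non-normal. The generic fibre has Picard number one and all fibres are irreducible, so $\rho(V/B)=1$.
\end{proof}

\begin{thebibliography}{Tan18b}

\bibitem[BT22]{BT22} F. Bernasconi and H. Tanaka, \emph{On del Pezzo fibrations in positive characteristic}, J. Inst. Math. Jussieu \textbf{21} (2022).

\bibitem[CD15]{CD15} C. Casagrande and S. Druel, \emph{Locally unsplit families of rational curves of large anticanonical degree on Fano manifolds}, Int. Math. Res. Not. (2015).

\bibitem[CTX15]{CTX15} P. Cascini, H. Tanaka and C. Xu, \emph{On base point freeness in positive characteristic}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015); arXiv:1305.3502.

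\bibitem[Eke87]{Eke87} T. Ekedahl, \emph{Foliations and inseparable morphisms}, Algebraic geometry, Bowdoin 1985, Proc. Sympos. Pure Math. \textbf{46}, Part 2, 1987.

\bibitem[FS20]{FS20} A. Fanelli and S. Schr\"oer, \emph{Del Pezzo surfaces and Mori fiber spaces in positive characteristic}, Trans. Amer. Math. Soc. \textbf{373} (2020).

\bibitem[JW21]{JW21} L. Ji and J. Waldron, \emph{Structure of geometrically non-reduced varieties}, Trans. Amer. Math. Soc. \textbf{374} (2021); arXiv:1909.04014.

\bibitem[KN82]{KN82} T. Kimura and H. Niitsuma, \emph{On Kunz's conjecture}, J. Math. Soc. Japan \textbf{34} (1982).

\bibitem[Kol91]{Kol91} J. Koll\'ar, \emph{Extremal rays on smooth threefolds}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{24} (1991).

\bibitem[Kol13]{Kol13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in Math. \textbf{200}, 2013.

\bibitem[KM98]{KM98} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Math. \textbf{134}, 1998.

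\bibitem[Lip69]{Lip69} J. Lipman, \emph{Rational singularities, with applications to algebraic surfaces and unique factorization}, Publ. Math. IH\'ES \textbf{36} (1969).

\bibitem[Mad16]{Mad16} Z. Maddock, \emph{Regular del Pezzo surfaces with irregularity}, J. Algebraic Geom. \textbf{25} (2016).

\bibitem[Mor82]{Mor82} S. Mori, \emph{Threefolds whose canonical bundles are not numerically effective}, Ann. of Math. \textbf{116} (1982).

\bibitem[PW22]{PW22} Zs. Patakfalvi and J. Waldron, \emph{Singularities of general fibers and the LMMP}, Amer. J. Math. \textbf{144} (2022); arXiv:1708.04268.

\bibitem[Rei94]{Rei94} M. Reid, \emph{Nonnormal del Pezzo surfaces}, Publ. Res. Inst. Math. Sci. \textbf{30} (1994).

\bibitem[Tan18a]{Tan18a} H. Tanaka, \emph{Minimal model program for excellent surfaces}, Ann. Inst. Fourier \textbf{68} (2018).

\bibitem[Tan18b]{Tan18b} H. Tanaka, \emph{Behavior of canonical divisors under purely inseparable base changes}, J. Reine Angew. Math. \textbf{744} (2018).

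\end{thebibliography}

\end{document}
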